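\documentclass[12pt]{amsart}
\usepackage{mathptmx,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{testing}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGU}{PGU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
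\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Residual finiteness growth and algebraic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a non-elementary hyperbolic group, or a finitely generated complex linear group with no infinite solvable normal subgroup. We show that the degree of its residual finiteness growth equals, up to a factor of five, the least dimension of the algebraic groups needed to represent $\Gamma$ faithfully. Under rigidity assumptions we use intersection growth to find the exact rate. It is cubic for a certain virtually free group, for infinitely many triangle groups and for infinitely many closed hyperbolic $3$-manifold groups.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{residual finiteness growth} $F_\Gamma(r)$ of a finitely generated group $\Gamma$ is the least $n$ such that every nontrivial element of length at most $r$ survives in a quotient of order at most $n$. It was introduced by Bou-Rabee \cite{Bou}. Upper bounds come from reducing a linear representation modulo primes, and their degree is the dimension of the Zariski closure \cite{BK,Fra}. A lower bound must account for all finite quotients at once. Bou-Rabee and Kaletha \cite{BK} obtained matching lower bounds for arithmetic Chevalley groups of higher rank, where the congruence subgroup property describes those quotients.

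Much less is known for hyperbolic groups, which can have a great many finite quotients. For a nonabelian free group, the growth lies between $r^{3/2-o(1)}$ and $r^3$. The lower bound is due to Bradford and Thom \cite{BT1}, following \cite{BM1,KM,Tho}, and $r^{3/2}$ is the conjectured answer \cite[\S3.1]{DFP}. Other hyperbolic and linear groups inherit this lower bound from their free subgroups. The survey \cite{DFP} asks for lower bounds that reflect the ambient algebraic group, in particular in rank one. On the qualitative side, Bou-Rabee and McReynolds \cite{BM2} characterized the linear hyperbolic groups using variants of $F_\Gamma$. We know of no published computation of $F_\Gamma$ for any non-elementary hyperbolic group.

In this article we determine the degree of $F_\Gamma$ up to an absolute factor for all such groups, and we compute $F_\Gamma$ exactly for many of them. The exact results use the \emph{intersection growth} of Biringer, Bou-Rabee, Kassabov and Matucci \cite{BBKM}, who observed that slow intersection growth forces a short element into every small index normal subgroup. The full intersection growth of a virtually free group is far too large for this to be sharp. We show that only a few families of almost simple quotients need to be counted, since all other quotients can be handled with words that do not depend on their number.

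We do not determine the growth of the free group itself, and we do not improve the bound of \cite{BT1} in that case.

\section{Definitions and statements of main results}

We write $f\preceq g$ if $f(r)\le Cg(Cr)$ for some constant $C$ and all $r\ge 1$. We write $f\approx g$ if $f\preceq g\preceq f$. Up to $\approx$, the function $F_\Gamma$ does not depend on the generating set.

The \emph{algebraic dimension} $\delta(\Gamma)$ is the least $d$ such that $\Gamma$ embeds in a finite product of linear algebraic groups, each of dimension at most $d$. These groups may be disconnected, and may be defined over fields of any characteristic. If there is no such embedding, $\delta(\Gamma)=\infty$. For a hyperbolic group one factor is always enough, as follows from Lemma~\ref{combine} below.

Call a finitely generated group \emph{admissible} if it is either
\begin{itemize}
\item a residually finite non-elementary hyperbolic group, or
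\item an infinite subgroup of some $\GL_N(\C)$ with no infinite solvable normal subgroup.
\end{itemize}

\begin{named}{Theorem~\ref{general}}
Let $\Gamma$ be admissible and put $\delta=\delta(\Gamma)$. Then
$$r^{\alpha}\preceq F_\Gamma(r)\preceq r^{\delta}\qquad\text{for every }\alpha<\delta/5,$$
where the upper bound is void if $\delta=\infty$. If $\delta>3$, the lower bound also holds for every $\alpha<2$.
\end{named}

In particular, the growth $r^{3/2}$ can only occur when $\delta=3$. Our second theorem shows that even then the upper bound is often the truth.

Consider the variety of irreducible representations $\Gamma\to\PGL_m(\C)$. Let $d_m(\Gamma)$ be the largest value of $\dim Z-(m^2-1)$ over those irreducible components $Z$ that contain a faithful representation. This is the number of parameters in which a faithful irreducible representation can be deformed, up to conjugacy.

\begin{named}{Theorem~\ref{cubic}}
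Let $\Gamma$ be a finitely generated Zariski dense subgroup of $\PGL_2(\C)$ with no subgroup of index $2$ or $3$. If $d_2(\Gamma)=0$ and $d_3(\Gamma)\le1$, then $F_\Gamma(r)\approx r^3$.
\end{named}

\begin{named}{Corollary~\ref{examples}}
We have $F_\Gamma(r)\approx r^3$ for each of the following groups:
\begin{enumerate}
\item the virtually free group $\Alt(5)*_{\Alt(4)}\Alt(5)$;
\item the hyperbolic triangle groups $(2,s,t)$ with $2,s,t$ pairwise coprime;
\item the fundamental group of $s/t$-surgery on the figure-eight knot, for all but finitely many slopes with $\gcd(s,6)=1$.
\end{enumerate}
\end{named}

So Bou-Rabee's cubic bound is sharp for a group containing a free group with finite index. Also, Mostow asked whether the asymptotics of residual finiteness characterize the arithmetic subgroups of a given algebraic group; see \cite{BK} and \cite[\S3.2]{DFP}. For the function $F_\Gamma$ the answer is no, even among cocompact lattices of $\PSL_2(\R)$. Indeed, the $(2,3,7)$ triangle group is arithmetic and the $(2,3,13)$ triangle group is not \cite{Tak}.

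There is a similar statement in every dimension.

\begin{named}{Theorem~\ref{rigid}}
Let $\Gamma$ be admissible with $\delta(\Gamma)<\infty$. Suppose that each finite index subgroup of $\Gamma$ has finitely many classes of irreducible representations of each degree over each algebraically closed field. Then $F_\Gamma(r)\approx r^{\delta(\Gamma)}$.
\end{named}

This applies to lattices in $\Sp(m,1)$ for $m\geq 2$. Hence the upper bound in Theorem~\ref{general} is attained by hyperbolic groups with arbitrarily large $\delta$.

\subsection{Earlier ideas used in the proofs}
Merging words by iterated commutators is standard in this subject \cite{BM1,KM}. The separation of the solvable radical follows Thom \cite{Tho}. Random walks were used to find elements of small order by Kozma and Thom \cite{KT}, and by Bradford and Thom \cite{BT1,BT2}, who used tori of small exponent in groups of Lie type. The pigeonhole argument is that of \cite{KM} and \cite[\S7]{BBKM}. What we add is the assignment of a dimension to each finite quotient with a unique, nonabelian, minimal normal subgroup. This single number controls both the algebraic group containing the quotient and the orders of many of its elements. We use the classification of finite simple groups.

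\section{Notation and basic properties of admissible groups}

From now on $\Gamma$ is admissible, and $|x|$ denotes word length in a fixed generating set. The letters $c$ and $C$ denote positive constants that do not depend on $n$ or $r$. Two quotients of $\Gamma$ are identified if they have the same kernel.

We fix a torsion-free normal subgroup $\Gamma_1$ of finite index, together with homomorphisms $\pi_1,\dots,\pi_s$ on $\Gamma_1$ whose kernels intersect trivially.

If $\Gamma$ is hyperbolic, it has finitely many conjugacy classes of torsion elements, so $\Gamma_1$ exists by residual finiteness. We take $s=1$ and let $\pi_1$ be the identity.

In the linear case, let $H$ be the identity component of the Zariski closure of $\Gamma$. Its quotient by its largest solvable normal subgroup is a product $H_1\times\dots\times H_s$ of adjoint simple groups, on which $\Gamma$ acts by conjugation. The group $\Gamma\cap H$ maps to this product with finite kernel and Zariski dense image. Let $\pi_i$ be the projection to $H_i$. By Selberg's lemma we can choose $\Gamma_1\le H$ so that $\Gamma_1$ and all $\pi_i(\Gamma_1)$ are torsion-free.

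Let $\pi$ be any one of the maps $\pi_i$. An element is \emph{essential} if it lies in $\Gamma_1\setminus\ker\pi$. Nonzero powers of essential elements are essential.

\begin{lem}\label{commutator}
Every finite index subgroup $\Gamma_0\le\Gamma_1$ has a finite subset $E$ with the following property. If $x,y\in\Gamma_0$ are essential, then $[x,y^t]$ is essential for some $t\in E$.
\end{lem}

\begin{proof}
In a torsion-free hyperbolic group, centralizers of nontrivial elements are cyclic and malnormal. Take $E=\{1,u,v\}$ with $[u,v]\neq1$. If $x$ commuted with $y,y^u$ and $y^v$, then $u$ and $v$ would normalize the centralizer of $y$. They would then lie in it, and so commute.

In the linear case $\pi(\Gamma_0)$ is Zariski dense in an adjoint simple group $H_i$. For $t\in\pi(\Gamma_0)$ consider the closed set of $(x,y)\in H_i^2$ with $[x,y^t]=1$. A pair in all of these sets has $x$ centralizing the whole conjugacy class of $y$, so $x=1$ or $y=1$. By the Noetherian property, finitely many $t$ already give the same intersection.
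\end{proof}

\begin{lem}\label{combine}
Let $\Gamma_0\le\Gamma_1$ have finite index. Given essential $x_1,\dots,x_l\in\Gamma_0$, there is an essential $x$ that lies in the normal closure in $\Gamma_0$ of each $x_i$ and satisfies
$$|x|\le C\Big(\sum_i |x_i|^{1/2}\Big)^2.$$
The constant does not depend on $l$ or on the $x_i$.
\end{lem}

\begin{proof}
Put $\|x\|=|x|+2\max_{t\in E}|t|$. For $t\in E$ we have
\begin{equation}\label{length}
\|[x,y^t]\|\le 2\|x\|+2\|y\|.
\end{equation}
Let $w_i=\|x_i\|^{1/2}$ and $w=\sum w_i$, and set $h_i=\lceil\log_2(w/w_i)\rceil$. Since $\sum 2^{-h_i}\le1$, Kraft's inequality gives a binary tree with $l$ leaves, the $i$th at depth at most $h_i$. Label the leaves by the $x_i$. Label each other vertex by an essential commutator $[x,y^t]$ of the labels of its children. The label of the root lies in all the required normal closures. By \eqref{length}, its length is at most $\sum 2^{h_i}w_i^2\le 2w^2$.
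\end{proof}

By a random walk we always mean the lazy simple random walk on a fixed finite generating set.

\begin{lem}\label{generic}
Let $\Delta\le\Gamma$ have finite index, and let $w$ be the result of $t$ steps of a random walk on $\Delta$. With probability at least $1-Ce^{-ct}$, some conjugate of $w$ by an element of $\Delta$ of bounded length has an essential power.
\end{lem}

\begin{proof}
In a non-elementary hyperbolic group, a random walk has finite order with exponentially small probability \cite{Sis}. This proves the hyperbolic case.

In a finitely generated complex linear group that is not virtually solvable, a random walk is a proper power with exponentially small probability \cite{LM}. Elements of finite order are proper powers. Suppose $\pi=\pi_i$, and apply this to the image of $\Delta$ in the automorphism group of the product of the factors in the $\Delta$-orbit of $H_i$. With the stated probability, a power of $w$ lies in $\Gamma_1$ and is nontrivial in one of these factors. Conjugating by one of finitely many elements of $\Delta$ moves that factor to $H_i$.
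\end{proof}

\begin{defn}
A class $\CC$ of finite quotients of $\Gamma$ is \emph{$\gamma$-cheap} if for every $n\ge1$ there is an essential element of length at most $Cn^\gamma$ that dies in all members of $\CC$ of order at most $n$.
\end{defn}

By Lemma~\ref{combine}, a finite union of $\gamma$-cheap classes is $\gamma$-cheap. As in \cite{BBKM}, the \emph{intersection growth} $i^\CC_\Gamma(n)$ is the index of the intersection of the kernels of the members of $\CC$ of order at most $n$.

\begin{lem}\label{pigeon}
If $\log i^\CC_\Gamma(n)\le Cn^\gamma$, then $\CC$ is $\gamma$-cheap.
\end{lem}

\begin{proof}
The group $\pi(\Gamma_1)$ contains a nonabelian free group. So there are more than $i^\CC_\Gamma(n)$ elements of $\Gamma_1$ of length $O(n^\gamma)$ with distinct images under $\pi$. Two of them, say $x$ and $y$, agree in every member of $\CC$ of order at most $n$. Take $x^{-1}y$.
\end{proof}

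In this paper a finite group is called \emph{monolithic} if it has a unique minimal normal subgroup and this subgroup is nonabelian. Reducing to such quotients costs only a constant factor.

\begin{pro}\label{reduction}
Let $\gamma>0$. If the monolithic quotients of $\Gamma$ form a $\gamma$-cheap class, then $F_\Gamma(r)\succeq r^{1/\gamma}$.
\end{pro}

\begin{proof}
Let $m_d$ be the least order of a solvable group of derived length $d$, with $m_0=1$. The derived length of a finite solvable group $R$ is $O(1+\log\log|R|)$, by \cite{Gla}. Hence $\sum_d 2^dm_d^{-\gamma/2}$ converges.

Fix $n$. For each $d$ with $m_d\le n$, choose an essential $y_d$ of length at most $C(n/m_d)^\gamma$ that dies in all monolithic quotients of order at most $n/m_d$. Starting with $y_d$, apply $d$ times an operation $x\mapsto[x,x^t]$ supplied by Lemma~\ref{commutator}. The result is an essential element $x_d$ in the $d$th derived subgroup of the normal closure of $y_d$. By \eqref{length}, $|x_d|\le C4^d(n/m_d)^\gamma$. Lemma~\ref{combine} merges the $x_d$ into an essential $x$ with
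$$|x|\le Cn^\gamma\Big(\sum_d 2^dm_d^{-\gamma/2}\Big)^2\le C'n^\gamma.$$

Let $G$ be a quotient of order at most $n$, whose solvable radical $R$ has derived length $d$. Then $\bar G=G/R$ has order at most $n/m_d$. The socle of $\bar G$ has trivial centralizer. So $\bar G$ embeds in the product of the monolithic groups $\bar G/C_{\bar G}(M)$, where $M$ runs over its minimal normal subgroups. Therefore $y_d$ maps into $R$, and both $x_d$ and $x$ die in $G$. We conclude that $F_\Gamma(C'n^\gamma)>n$.
\end{proof}

\section{Almost simple groups of Lie type}

We first recall the description of automorphisms of groups of Lie type from \cite[\S\S2.2, 2.5]{GLS}. Let $X$ be an adjoint simple algebraic group over $\overline{\F}_p$. Let $T\le B$ be its standard maximal torus and Borel subgroup, let $W$ be its Weyl group, and let $\Sigma\le\Sym(3)$ be its group of standard algebraic graph automorphisms.

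Let $\phi$ be the $p$-power Frobenius map, and say that $g\phi^j$ has \emph{level} $p^j$ for $g\in\Sigma$. There are three exceptions: $B_2$ and $F_4$ with $p=2$, and $G_2$ with $p=3$. In these cases we let $\phi$ be the special isogeny whose square is the Frobenius map, and $\phi^j$ has level $p^{j/2}$.

Every finite simple group of Lie type is of the form $S=O^{p'}(X^\sigma)$, where $\sigma=g_1\phi^a$ with $g_1\in\Sigma$ and $a\ge1$. (We count the Tits group as sporadic.) We have $X^\sigma=ST^\sigma$, the index $[X^\sigma:S]$ is bounded in terms of the rank, and
$$\Aut(S)=X^\sigma\rtimes\big((C_\Sigma(g_1)\times\langle\phi\rangle)/\langle\sigma\rangle\big).$$

Let $S\le A\le\Aut(S)$. The exponent of $\phi$ defines a homomorphism $A\to\Z/a\Z$. Let $f$ be the order of its image and $A_0$ its kernel. Then
\begin{equation}\label{algebraic}
[A:A_0]=f\qquad\text{and}\qquad S\le A_0\le X\rtimes\Sigma.
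\end{equation}
Choose $\tau=g_2\phi^{a/f}$ so that $A$ meets the coset $X^\sigma\tau$, and let $q$ be the level of $\tau$. Then $\sigma$ has level $q^f$, so $|S|$ is within a factor of $q^{f\dim X}$ that depends only on the rank.

Let $b$ be the order of $g_2$, except that $b=2$ if $\tau$ is an odd power of a special isogeny. In all cases $\tau^b$ acts on $T$ by $t\mapsto t^{q^b}$. Note that $b=1$ in type $A_1$, that $b=1$ in type $B_2$ unless $p=2$, and that $b\le2$ outside type $D_4$. We fix these choices once for each isomorphism type of $A$.

The next lemma finds many elements whose order is governed by $q$, rather than by the size of the field of definition of $S$.

\begin{lem}\label{orders}
There are a constant $c>0$ and a positive integer $K$, depending only on the type of $X$, such that at least $c|A|/f$ elements of $A$ have order dividing $Kf(q^b-1)$.
\end{lem}

\begin{proof}
Call such elements \emph{good}. The group $A$ contains a coset $St_0\tau$ with $t_0\in T^\sigma$, and $[A:S]=O(f)$. It suffices to show that a positive proportion of this coset is good. Put
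$$B_0=B\cap S,\qquad T_0=T\cap S,\qquad Y=B_0t_0\tau.$$
We first show that at least half of $Y$ is good.

Since $\tau^f\sigma^{-1}\in\Sigma$, the order of $\tau$ in $\Aut(S)$ is $m=lf$ with $l\le3$. Write $y\in Y$ as $ut\tau$, where $u\in B_0$ is unipotent and $t\in T_0t_0$. Then $y^m\in B^\sigma$, and its image in $T$ is
$$N(t)=t\,\tau(t)\cdots\tau^{m-1}(t).$$
This element is fixed by $\tau$, so $N(t)^{q^b-1}=1$. Thus $y^{m(q^b-1)}$ is unipotent.

Let $p_0\ge3$ be a large constant. If $p\le p_0$, unipotent elements have bounded order, and all of $Y$ is good for a suitable $K$.

Suppose $p>p_0$. Let $\lambda:\mathbb G_m\to T$ be the cocharacter on which every simple root restricts to the identity. It is fixed by $\Sigma$, so $\lambda(z)\in T^\sigma$ for $z\in\F_{q^f}^*$. If $\beta$ is a positive root of height $h$, then
$$\beta\big(N(\lambda(z))\big)=\mathrm{Norm}_{\F_{q^f}/\F_q}(z)^{lh}.$$
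The norm is surjective, so the character $\beta\circ N$ of $T^\sigma$ has order at least $(q-1)/3h$. Since $T_0$ has bounded index in $T^\sigma$, the proportion of $t\in T_0t_0$ with $\beta(N(t))=1$ is $O(1/q)$. If $p_0$ is large enough, it follows that for at least half of all $t$ no root is trivial on $N(t)$. For these $t$, the element $y^m$ is conjugate in $B$ to $N(t)$. Then $y^{m(q^b-1)}=1$, and $y$ is good provided that $6$ divides $K$.

Now let the coset $St_0\tau$ act on the set of $S$-conjugates of $B_0$. The elements that fix $B_0$ are exactly those of $Y$. For a uniformly random $z\in St_0\tau$, let $\nu(z)$ be the number of fixed points. Goodness is invariant under conjugation, so
$$\mathbb E\big[\nu(z)\,1_{z\text{ good}}\big]\ \ge\ \frac{[S:B_0]}{|S|}\cdot\frac{|Y|}2=\frac12 .$$
By the Bruhat decomposition, $S$ has at most $|W|$ orbits on ordered pairs of conjugates of $B_0$. Each orbit contributes $0$ or $1$ to $\mathbb E[\nu(z)^2]$. By the Cauchy--Schwarz inequality, $z$ is good with probability at least $1/(4|W|)$.
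\end{proof}

\section{Residual finiteness growth of hyperbolic and linear groups}

Let $G$ be a monolithic quotient of $\Gamma$ with socle $S^k$. The stabilizer $\Delta_i\le\Gamma$ of the $i$th simple factor has index $k$. Its action on that factor is an epimorphism $\psi_i:\Delta_i\to A$, where $S\le A\le\Aut(S)$ is independent of $i$ up to isomorphism. The kernel of $\Gamma\to G$ is $\bigcap_i\ker\psi_i$, and $G$ embeds in $A\wr\Sym(k)$.

If $S$ is of Lie type, we attach to $G$ the data $X,p,f,q,b$ of $A$ and define the \emph{dimension} of $G$ to be
$$D=kf\dim X.$$
Otherwise we put $D=\infty$. We show first that quotients of large dimension are cheap, however many of them there are.

\begin{pro}\label{universal}
Let $\eps>0$.
\begin{enumerate}
\item For some finite $D_0$, the monolithic quotients with $D>D_0$ form an $\eps$-cheap class.
\item Those with given finite values of $D$ and $b$ form a $(\frac{b+2}D+\eps)$-cheap class.
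\item Those with given finite values of $D$, $b$ and $p$ form a $(\frac bD+\eps)$-cheap class.
\end{enumerate}
\end{pro}

\begin{proof}
Fix the type of $X$, the numbers $k$ and $b$, and a number $D'>0$. Let $\CC$ be the class of quotients with these data and with $D\ge D'$. A member of order at most $n$ has
$$q\le Q:=Cn^{1/D'}\qquad\text{and}\qquad f\le C\log n.$$
Choose a normal subgroup $\Gamma_0$ of $\Gamma$, of finite index $e$, contained in $\Gamma_1$ and in every subgroup of index $k$. We may assume that $n$ is large.

Let $\Delta$ be a subgroup of index $k$, and let $\psi:\Delta\to A$ be one of the maps $\psi_i$ coming from a member of $\CC$ of order at most $n$. By \cite{BGT,PS}, every connected Cayley graph of a finite simple group $S$ of Lie type has diameter at most $(\log|S|)^C$, where $C$ depends only on the rank. We have $[A:S]=O(\log n)$, so Schreier's lemma shows that $A$ has diameter $(\log n)^{O(1)}$ too.

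The spectral gap of the random walk on $A$ is at least a constant times the inverse square of the diameter. So after a suitable number $t=(\log n)^{O(1)}$ of steps, with $t\ge\log n$, each element of $A$ has probability at least $1/(2|A|)$. By Lemmas~\ref{generic} and~\ref{orders}, with probability at least $c/\log n$ the walk on $\Delta$ has a conjugate $w\in\Delta$ of length $O(t)$ such that
\begin{equation}\label{success}
w^e\text{ is essential}\qquad\text{and}\qquad \psi(w)^{Kf(q^b-1)}=1.
\end{equation}
There are finitely many $\Delta$. There are $n^{O(1)}$ possible maps $\psi$, because $|\Aut(S)|\le|S|^2$. Take $\lceil(\log n)^3\rceil$ independent walks on each $\Delta$ and apply the union bound. We obtain a set $\mathcal W$ of $(\log n)^{O(1)}$ elements, each of length $(\log n)^{O(1)}$, which contains a solution of \eqref{success} for every $\psi$. We discard those $w\in\mathcal W$ for which $w^e$ is not essential.

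Apply Lemma~\ref{combine} in $\Gamma_0$ to the elements $w^{eKf(q^b-1)}$, for all $w\in\mathcal W$ and all possible $f$ and $q$. Each subgroup $\Gamma_0\cap\ker\psi$ is normal in $\Gamma_0$ and contains one of these elements, so it contains the resulting element $x$. Hence $x$ dies in every member of $\CC$ of order at most $n$. If $q$ can take $M$ values, then
\begin{equation}\label{cost}
|x|\le M^2Q^b(\log n)^{O(1)}.
\end{equation}
In general $M=O(Q)$, and in a fixed characteristic $M=O(\log n)$. A given finite $D$ allows only finitely many $X$ and $k$, so (2) and (3) follow.

For (1), observe that if all elements of all members $G$ of a class have order at most $C|G|^{\eps/3}$, then the class is $\eps$-cheap. Indeed, we can apply Lemma~\ref{combine} to the first $Cn^{\eps/3}$ powers of a fixed essential element.

An element of $\Aut(S)\wr\Sym(k)$ has order at most $e^{o(k)}|S|^2$, by Landau's bound for orders in $\Sym(k)$. So the observation covers all $k$ beyond some $k_0$.

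For $k\le k_0$, it applies whenever the elements of $\Aut(S)$ have order $O(|S|^{\eps/3})$. This holds for sporadic groups, and for alternating groups by Landau's bound. It also holds for classical groups of sufficiently large rank. Indeed, if the natural module is $\F_u^m$ with $m$ large, then orders in $\Aut(S)$ are $O(u^m\log u)$, while $|S|\ge u^{m^2/5}$.

Only finitely many pairs $(X,k)$ remain. For these we use \eqref{cost} with $D'>5/\eps$.
\end{proof}

Quotients of small dimension are cheap for a different reason.

\begin{lem}\label{unfaithful}
Let $D_1\le\delta(\Gamma)$ be a positive integer. Some nontrivial element of $\Gamma_1$ dies in all monolithic quotients with $D<D_1$.
\end{lem}

\begin{proof}
By \eqref{algebraic}, $A$ embeds in $(X\rtimes\Sigma)\wr\Sym(f)$. So a monolithic quotient of Lie type embeds in the group of $\overline{\F}_p$-points of
$$\mathbf G=(X\rtimes\Sigma)\wr\Sym(kf).$$
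We regard $\mathbf G$ as an affine group scheme of finite type over $\Z$, with fibers of dimension $D$. Finitely many such schemes have $D<D_1$.

For each of them, $\Hom(\Gamma,\mathbf G)$ is a scheme of finite type over $\Z$, so it has finitely many irreducible components. The generic point of a component is a representation of $\Gamma$ in $\mathbf G(L)$ for some field $L$. An element killed at all the generic points is killed by every representation in $\mathbf G$ over any field.

Let $N$ be the intersection of the kernels of all these finitely many generic representations. If $N\cap\Gamma_1$ were trivial, $\Gamma$ would embed in the product of the finite group $\Gamma/\Gamma_1$ and finitely many algebraic groups of dimension less than $D_1$. This contradicts $D_1\le\delta(\Gamma)$.
\end{proof}

\begin{thm}\label{general}
Let $\Gamma$ be admissible and put $\delta=\delta(\Gamma)$. Then
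$$r^{\alpha}\preceq F_\Gamma(r)\preceq r^{\delta}\qquad\text{for every }\alpha<\delta/5,$$
where the upper bound is void if $\delta=\infty$. If $\delta>3$, the lower bound also holds for every $\alpha<2$.
\end{thm}

\begin{proof}
The upper bound is Proposition~\ref{upper}. For the lower bound, let $\alpha>0$ and choose an integer $D_1\le\delta$ with $5\alpha<D_1$. Choose $\pi$ among the $\pi_i$ so that the element given by Lemma~\ref{unfaithful} is essential. The monolithic quotients with $D<D_1$ then form a $0$-cheap class.

By Proposition~\ref{universal}, the others form a finite union of $(5/D_1+\eps)$-cheap classes, for any $\eps>0$. Proposition~\ref{reduction} gives $F_\Gamma(r)\succeq r^\alpha$.

If $\delta>3$, repeat the argument with $D_1=4$. It is enough to check that $(b+2)/D\le1/2$ whenever $D\ge4$. In type $A_1$ we have $b=1$ and $D\ge6$. In type $D_4$ we have $b\le3$ and $D\ge28$. In the other types $b\le2$ and $D\ge8$.
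\end{proof}

\section{Intersection growth and rigid groups}

The loss in Theorem~\ref{general} comes from quotients with $\delta\le D\le5\delta$. When these are few, Lemma~\ref{pigeon} does better than Proposition~\ref{universal}. We use the bound $\log i^\CC_\Gamma(n)\le\sum\log|G|$, where the sum is over members of $\CC$ of order at most $n$.

\begin{thm}\label{cubic}
Let $\Gamma$ be a finitely generated Zariski dense subgroup of $\PGL_2(\C)$ with no subgroup of index $2$ or $3$. If $d_2(\Gamma)=0$ and $d_3(\Gamma)\le1$, then $F_\Gamma(r)\approx r^3$.
\end{thm}

\begin{proof}
Every nontrivial normal subgroup of $\Gamma$ is Zariski dense. So $\Gamma$ is admissible, and we can take $\pi$ to be the inclusion. Proposition~\ref{upper} gives the upper bound. By Proposition~\ref{reduction}, it remains to show that the monolithic quotients are $\frac13$-cheap.

Proposition~\ref{universal} deals with all of them except those with $D\le3(b+2)$. These have type $A_1$ with $D\in\{3,6,9\}$, or type $A_2$ with $D=8$, or type $B_2$ with $D=10$ and $b=p=2$.

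The last class is $\frac13$-cheap by Proposition~\ref{universal}(3). A quotient with parameters $k$ and $f$ gives a subgroup $\psi_1^{-1}(A_0)$ of index $kf$ in $\Gamma$, so $D=6$ and $D=9$ do not occur. In the remaining cases $k=f=1$. Since $\Gamma$ has no subgroup of index $2$, we are left with quotients $S\le G\le X^\sigma$, where
$$X^\sigma=\PGL_2(q),\quad\PGL_3(q)\quad\text{or}\quad\PGU_3(q).$$

Let $m\in\{2,3\}$, and consider a component of the variety of irreducible representations in $\PGL_m(\C)$ that contains no faithful representation. An irreducible complex variety is not a countable union of proper closed subsets. So a nontrivial normal subgroup of $\Gamma$ dies on the whole component. That subgroup is infinite, and so contains an essential element. By Lemma~\ref{combine}, a single essential $x_0$ dies on all such components, for both values of $m$. The quotients in which $x_0$ dies form a $0$-cheap class, and we set them aside.

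Let $R_m$ be the open subscheme of $\Hom(\Gamma,\PGL_m)$, over $\Z$, consisting of the absolutely irreducible representations in which $x_0$ survives. Its complex fiber has dimension at most $d_m+m^2-1$, where $d_m=d_m(\Gamma)$. The same bound then holds over $\overline{\F}_p$ for all $p$ outside a finite set $P$.

Suppose $p\notin P$. We claim that $\sigma$ has $O(q^{d_m+m^2-1})$ fixed points on $R_m(\overline{\F}_p)$. To see this, realize $\PGL_m$ as the automorphism group of the matrix algebra. Then $R_m$ lies in a vector space of tuples of linear maps, and its closure has degree bounded independently of $p$. The graph automorphism is conjugation by a linear map, so $\sigma$ extends to a bijective $q$-semilinear map of this vector space. In a suitable basis, its fixed points are the vectors with coordinates in $\F_q$. A variety of dimension $d$ and bounded degree contains $O(q^d)$ such vectors, which proves the claim.

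Each remaining quotient with parameter $q$ gives, by conjugation, at least $|S|\ge cq^{m^2-1}$ of these fixed points. So there are $O(q^{d_m})$ such quotients. By Chebyshev's bound, the class $\CC$ of remaining quotients with this $m$ and with $p\notin P$ satisfies
$$\log i^\CC_\Gamma(n)\ \le\ C\!\!\sum_{\substack{q\text{ a prime power}\\ q\le Cn^{1/(m^2-1)}}}\!\! q^{d_m}\log q\ =\ O\big(n^{(d_m+1)/(m^2-1)}\big).$$
The exponent is $1/3$ for $m=2$ and at most $1/4$ for $m=3$. So both classes are $\frac13$-cheap, by Lemma~\ref{pigeon}.

Finally, fix $p\in P$. For $m=3$, Proposition~\ref{universal}(3) applies, since $b/D\le1/4$. For $m=2$, every element of $\PGL_2(q)$ has order dividing $p$, $q-1$ or $q+1$. Apply Lemma~\ref{combine} to $x_0^p$ and to the elements $x_0^{q\pm1}$, where $q$ runs over the powers of $p$ up to $Cn^{1/3}$. The square roots of their lengths are bounded by a geometric series, so the resulting element has length $O(n^{1/3})$.
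\end{proof}

\begin{thm}\label{rigid}
Let $\Gamma$ be admissible with $\delta(\Gamma)<\infty$. Suppose that each finite index subgroup of $\Gamma$ has finitely many classes of irreducible representations of each degree over each algebraically closed field. Then $F_\Gamma(r)\approx r^{\delta(\Gamma)}$.
\end{thm}

\begin{proof}
Put $\delta=\delta(\Gamma)$, and choose $\pi$ as in the proof of Theorem~\ref{general} with $D_1=\delta$. In view of Proposition~\ref{universal}(1), it suffices to show that the class $\CC$ of monolithic quotients of a given finite dimension $D\ge\delta$ is $\frac1\delta$-cheap.

Such a quotient is determined by $\ker\psi_1$. Let $\Delta=\psi_1^{-1}(A_0)$, a subgroup of index $kf\le D$. By \eqref{algebraic}, $A_0$ acts on the Lie algebra of $X$. The group $S$ acts nontrivially on some composition factor. That factor is faithful for $A_0$, because every nontrivial normal subgroup of $A_0$ contains $S$. So $\ker\psi_1$ is the kernel of an irreducible representation of $\Delta$ over $\overline{\F}_p$ of degree at most $D$.

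By hypothesis, the irreducible representations of $\Delta$ of a given degree form finitely many conjugation orbits. These all have the same dimension, so they are the components of an open subset of the representation variety. That variety is defined by a fixed finite set of equations over $\Z$. By B\'ezout's theorem, the number of orbits is therefore bounded independently of $p$.

Thus $\CC$ has boundedly many members in each characteristic. A member of order at most $n$ has $p\le Cn^{1/D}$, and there are $O(n^{1/D}/\log n)$ such primes. So $\log i^\CC_\Gamma(n)=O(n^{1/D})$, and Lemma~\ref{pigeon} applies.
\end{proof}

\begin{exa}
Let $\Gamma$ be a lattice in $L=\Sp(m,1)$ with $m\ge2$, or in $L=F_4^{-20}$. The superrigidity theorems of Corlette \cite{Cor} and Gromov--Schoen \cite{GS} have the following standard consequences for finite index subgroups of $\Gamma$. Every representation in positive characteristic has finite image. In characteristic zero all traces are algebraic numbers, and the Zariski closure of an infinite image has dimension at least $\dim L$.

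It follows that traces are constant on each component of each representation variety, so Theorem~\ref{rigid} applies with $\delta(\Gamma)=\dim L$. Hence $F_\Gamma(r)\approx r^{(m+1)(2m+3)}$ in the first case, and $F_\Gamma(r)\approx r^{52}$ in the second. The congruence subgroup property is not needed.
\end{exa}

\section{Hyperbolic groups of cubic growth}

\begin{cor}\label{examples}
We have $F_\Gamma(r)\approx r^3$ for each of the following groups:
\begin{enumerate}
\item the virtually free group $\Alt(5)*_{\Alt(4)}\Alt(5)$;
\item the hyperbolic triangle groups $(2,s,t)$ with $2,s,t$ pairwise coprime;
\item the fundamental group of $s/t$-surgery on the figure-eight knot, for all but finitely many slopes with $\gcd(s,6)=1$.
\end{enumerate}
\end{cor}

\begin{proof}
Each group has finite abelianization of order prime to $6$, and so has no subgroup of index $2$ or $3$. We check the other hypotheses of Theorem~\ref{cubic}. A subgroup of $\PGL_2(\C)$ that is not virtually solvable is Zariski dense.

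(1) We recall the classical embedding of this amalgam. The field $L=\Q_2(\sqrt5)$ is unramified over $\Q_2$, has residue field $\F_4$, and splits the Hamilton quaternions. So the binary icosahedral group embeds in $\SL_2(L)$, where it preserves a lattice. Its image $I\cong\Alt(5)$ in $\PGL_2(L)$ fixes the corresponding vertex $v$ of the $5$-regular Bruhat--Tits tree. The kernel of reduction to $\PGL_2(\F_4)$ is a pro-$2$ group, so $I$ acts faithfully on the five neighbors of $v$.

The quaternion $h=1+i$ maps the lattice into itself and has determinant $2$. So $hv$ is adjacent to $v$. Moreover $h$ normalizes the group of Hurwitz units, whose image in $I$ is $\Alt(4)$. This subgroup is therefore the stabilizer of the edge $\{v,hv\}$ both in $I$ and in $hIh^{-1}$. The natural map from the Bass--Serre tree of $I*_{\Alt(4)}hIh^{-1}$ to the Bruhat--Tits tree is locally bijective, hence an isomorphism. So the amalgam embeds in $\PGL_2(L)$, and thus in $\PGL_2(\C)$.

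For $m=2,3$ there are finitely many conjugacy classes of embeddings of $\Alt(5)$ in $\PGL_m(\C)$. Each restricts irreducibly to $\Alt(4)$, so the image of $\Alt(4)$ has finite centralizer. The amalgam therefore has finitely many classes of faithful representations in $\PGL_m(\C)$. The faithful representations are dense in any component that contains one, so $d_2=d_3=0$.

(2) The group $\langle x,y,z\mid x^2=y^s=z^t=xyz=1\rangle$ is a lattice in $\PSL_2(\R)$. Let $\rho$ be an irreducible representation in $\PGL_m(\C)$, and let $c_1,c_2,c_3$ be the dimensions of the conjugacy classes of $\rho(x),\rho(y),\rho(z)$. Weil's formula \cite{Wei} gives
$$\dim H^1(\Gamma,\mathrm{Ad}\,\rho)=c_1+c_2+c_3-2(m^2-1).$$
For $m=2$ this is at most $2+2+2-6=0$. The class of an involution in $\PGL_3(\C)$ has dimension $4$, so for $m=3$ it is at most $4+6+6-16=0$. Hence $d_2=d_3=0$.

(3) By Thurston's Dehn surgery theorem, all but finitely many fillings are closed hyperbolic manifolds in which the core curve has infinite order. The irreducible $\PGL_m(\C)$-characters of the knot group form a variety of dimension $m-1$ for $m=2,3$. This is classical for $m=2$, and is proved in \cite{HMP} for $m=3$.

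Suppose that a filled group $\Gamma$ has $d_m(\Gamma)\ge m-1$. Then some entire component of irreducible representations of the knot group kills the filling slope and contains a faithful representation of $\Gamma$. This component cannot kill a second slope, for then the peripheral subgroup, and with it the core curve, would have finite image. So each of the finitely many components excludes at most one slope. For the other slopes, $d_2=0$ and $d_3\le1$.
\end{proof}

The free group of rank two has $d_2=3$, so it lies outside these results. Its conjectured growth $r^{3/2}$ would give a positive answer to the following question.

\begin{quest}
Is there an admissible group $\Gamma$ with $F_\Gamma(r)\preceq r^\alpha$ for some $\alpha<\delta(\Gamma)$?
\end{quest}

\appendix
\section{The upper bound}

The following estimate is essentially that of Bou-Rabee--Kaletha \cite{BK} and Franz \cite{Fra}. We include a proof because we need it for arbitrary algebraic groups over arbitrary fields.

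\begin{pro}\label{upper}
If $\Gamma$ is finitely generated and $\delta=\delta(\Gamma)$ is finite, then $F_\Gamma(r)\preceq r^{\delta}$.
\end{pro}

\begin{proof}
Treating each factor separately, we may assume that $\Gamma$ is an infinite subgroup of $\GL_N(R)$, where $R$ is a finitely generated domain, and that its Zariski closure has dimension at most $\delta$. Fix equations over $R$ for that closure. After inverting one element of $R$, every specialization of these equations defines a variety of dimension at most $\delta$ and bounded degree. So any ring homomorphism $R\to\F_u$ sends $\Gamma$ to a group of order $O(u^\delta)$.

By Noether normalization, after inverting an integer we may assume that $R$ is finite over a polynomial ring in $s$ variables over $\Z[1/M]$ or over $\F_p$. In positive characteristic $s\ge1$, since $\Gamma$ is infinite.

Let $x\neq1$ have length at most $r$, and let $a$ be a nonzero entry of $x-1$. Represent multiplication by elements of $R$ by matrices over the field of rational functions, and clear denominators in the entries of the generators. Taking the determinant of multiplication by $a$ gives a nonzero polynomial $P\in aR$ of degree $O(r)$. In characteristic zero, $P$ has integer coefficients of size $e^{O(r)}$.

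By the Lang--Weil estimates, there are at least $cu^s$ homomorphisms $R\to\F_u$ for all $u$ in a suitable set. In characteristic $p$, we can take all large powers of some fixed power of $p$. In characteristic zero, the Chebotarev theorem lets us take a set of primes of positive density.

If $P$ is nonzero over $\F_u$, it has $O(ru^{s-1})$ zeros in $\F_u^s$. Each zero extends to boundedly many homomorphisms from $R$. So once $u\ge Cr$, some homomorphism does not kill $P$, and hence does not kill $a$.

In characteristic $p$ there is an allowed $u\ge Cr$ with $u=O(r)$. In characteristic zero, the product of the allowed primes in $[Cr,2Cr]$ exceeds every coefficient of $P$ when $C$ is large, so $P$ is nonzero modulo one of them. In both cases $x$ survives in a quotient of order $O(r^\delta)$.
\end{proof}

\end{document}
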